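\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator*{\ave}{ave}

\title{The Exact Asymptotic Risk of\\ Sparse Principal Components Analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}\textbf{Extended Abstract}\end{center}
{\small
Johnstone and Lu proved that a sparse principal component in a single factor
model can be estimated consistently when the dimension $p$ is comparable to
the sample size $n$. Later work found the minimax rate of convergence up to
constant factors. Here we find the risk itself.

For every component, sparse or not, the best attainable squared cosine between
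estimate and truth is given asymptotically by the maximizer of a function of
one variable. No estimator can do better, even if it is told the magnitudes of
the coordinates, and a single estimator does this well for all components. The
result is uniform in $p$, and the signal strength may tend to zero or to
infinity. For sparse components the function is explicit and locates the
boundary between consistency and inconsistency.

We also obtain the minimax risk over sparse $\ell_0$ and weak $\ell_q$ balls,
$0<q<2$, to within a factor $1+o(1)$. One formula covers the range in which the
risk vanishes, where it gives the sharp constant, and the range in which the
risk rises from zero to one.

Finally, we modify the algorithm of Johnstone and Lu by selecting a larger
subset and adding one regression and shrinkage step. The resulting estimator
attains the sharp constant without knowing the sparsity. When $p\asymp n$ and
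the signal strength is fixed, it does so for up to $o(\sqrt n)$ significant
coordinates, and it never forms the $p\times p$ covariance matrix.
\par}

\section{Introduction}

Let $x_1,\dots,x_n\in\mathbb R^p$ follow the single component model
\begin{equation}\label{model}
 x_i=v_i\rho+\sigma z_i,\qquad v_i\sim N(0,1),\quad z_i\sim N_p(0,I),
\end{equation}
with all $v_i$ and $z_i$ independent. We take $\sigma$ as known and equal to
one, and write $\rho=\sqrt\theta\,u$ with $\|u\|=1$. An estimator is a unit
vector $\hat u$, possibly randomized, and its loss is
$\sin^2\angle(\hat u,u)=1-\ip{\hat u}{u}^2$. The effective sample size is
\[
 N=\frac{n\theta^2}{1+\theta}.
\]
We let $p$, $\theta$ and $u$ depend on $n$, and assume throughout that
$n\to\infty$ and $N\to\infty$.

Johnstone and Lu (2004) considered $p/n\to c>0$, with $\theta$ tending to a
positive limit. They showed that ordinary principal components analysis (PCA)
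is inconsistent. Their main result, Theorem~5, is that PCA on the coordinates
of largest variance is consistent when $\rho$ stays in a fixed weak $\ell_q$
ball. To set thresholds they used the noise variance $1/N$, on the heuristic
basis of fixed-$p$ theory.

Vu and Lei (2012), Birnbaum et al.\ (2013) and Cai, Ma and Wu (2013) then found
the minimax rates. For $k$-sparse $u$ the risk is of order
$\min\{1,k\log(ep/k)/N\}$. To our knowledge the upper and lower bounds have
been matched only up to constant factors.

This paper makes three claims:

(a) the best attainable angle can be computed for every $u$
(Theorem~\ref{th:angle});

(b) the minimax risk over sparse balls is given by an explicit formula, whether
or not it tends to zero (Theorem~\ref{th:minimax});

(c) in the setting of Johnstone and Lu, and well beyond it, a fast algorithm
attains this risk (Theorem~\ref{th:alg}).

An example shows what the rates leave out. Take $\theta=1$ and a $k$-sparse
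$u$, with $k\to\infty$ and $k/p\to0$, and put
$n^*=2k\log(p/k)/(1-\log2)\approx6.52\,k\log(p/k)$. Suppose first that the
nonzero entries have equal magnitude. With $0.99\,n^*$ observations no
estimator achieves a nonvanishing correlation over all such $u$. With
$1.01\,n^*$ observations consistent estimation is possible. Unequal entries are
harder: with $2n^*$ observations, the minimax risk over all $k$-sparse vectors
still converges to about $0.34$.

\section{The limits of estimation: (in)consistency of the best estimator}

Let $\cO(u)$ be the set of vectors obtained from $u$ by permuting coordinates
and changing signs. To know that the component lies in $\cO(u)$ is to know the
ordered magnitudes $|u|_{(1)}\ge\dots\ge|u|_{(p)}$. Any sparsity assumption of
the usual kind conveys less information than this.

The answer involves two functions. The first depends only on the signal
strength:
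\[
 H(\omega)=\tfrac12\{\theta\omega-\log(1+\theta\omega)\}.
\]
The second comes from the Gaussian sequence model $y=\sqrt r\,U+g$, where $U$
is uniform on $\cO(u)$ and $g\sim N_p(0,I)$. Let $\psi_u(r)$ be the
Kullback--Leibler divergence of the law of $y$ from $N_p(0,I)$. It is convex in
$r$, and $2\psi_u'(r)=E\|E(U\mid y)\|^2$ is the fraction of energy recovered in
that model (Guo, Shamai and Verd\'u 2005). For $t>0$ put
\begin{equation}\label{Phi}
 h_u(\omega)=\sup_{r\ge0}\{r\omega/2-\psi_u(r)\},\qquad
 \Phi_u(t)=\max_{0\le\omega\le1}\{tH(\omega)-h_u(\omega)\}.
\end{equation}
Let $\omega_u(t)$ be the largest maximizer. It is nondecreasing in $t$.

\begin{theorem}\label{th:angle}
For each $\epsilon\in(0,\frac12)$ there is a number $\nu_0(\epsilon)$ such that
the following hold for all $p$ and $\theta$ whenever
$\min(n,N)\ge\nu_0(\epsilon)$.

(i) For every unit vector $u$ and every estimator $\hat u$,
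\[
 \ave_{u'\in\cO(u)}E_{u'}\cos^2\angle(\hat u,u')
 \le\omega_u\bigl((1+\epsilon)n\bigr)+\epsilon .
\]

(ii) There is a single estimator $\hat u$ such that, for every unit vector $u$,
\[
 E_u\cos^2\angle(\hat u,u)\ge\omega_u\bigl((1-\epsilon)n\bigr)-\epsilon .
\]
\end{theorem}

The proof is in Appendices \ref{a:entropy} and \ref{a:angle}. The optimal risk
is thus $1-\omega_u(n)$, up to an arbitrarily small relative change in sample
size. This proviso is needed because $\omega_u$ can jump, as in the example
above. Since one estimator serves for all $u$, the minimax risk over any union
$\Theta$ of sets $\cO(u)$ is, in the same sense, $1-\inf_{u\in\Theta}\omega_u(n)$.
The estimator uses $\theta$ only through an upper bound of the right order. It
is not computationally efficient.

We show in Appendix \ref{a:prelim} that $\omega=\omega_u(n)$ solves
\begin{equation}\label{fixed}
 \omega=2\psi_u'\Bigl(\frac{n\theta^2\omega}{1+\theta\omega}\Bigr).
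\end{equation}
So PCA behaves like a sequence model with noise variance
$(1+\theta\omega)/(n\theta^2\omega)$. At $\omega=1$ this is the value $1/N$ used
by Johnstone and Lu. As a formal check, an $N_p(0,I/p)$ prior has
$2\psi'(r)=r/(p+r)$. With $c=p/n$, the nonzero root of (\ref{fixed}) is then
$(1-c/\theta^2)/(1+c/\theta)$, which is the formula of Paul (2007) for ordinary
PCA.

Variational formulas of this kind are known in Bayesian models with $p\asymp n$.
Miolane (2017) treats independent coordinates with a fixed law, and Aubin et
al.\ (2019) and Reeves (2020) allow dependence. Barbier and Macris (2019) find
the mutual information when a fraction $n^{-\beta}$ of the coordinates is
nonzero, for $\beta<1/3$. Theorem~\ref{th:angle} differs from these results in
three ways: the aspect ratio is unrestricted, the coordinates are arbitrary,
and the bound is attained at each fixed $u$ with no prior supplied.

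\medskip
For sparse vectors the formula is explicit. Write
\[
 Q_u(m)=\sum_{j\le m}|u|_{(j)}^2,\qquad D(m)=m\log(ep/m),\qquad D(0)=0,
\]
and consider the condition
\begin{equation}\label{S}
 Q_u(K)\to1\quad\text{for some } K\le p \text{ with } K=o(N).
\end{equation}

\begin{corollary}\label{cor}
If (\ref{S}) fails, no estimator is consistent uniformly on $\cO(u)$. If
(\ref{S}) holds, let $m_t$ be any maximizer of
\[
 tH\bigl(Q_u(m)\bigr)-D(m),\qquad m=0,1,\dots,p .
\]
Then both parts of Theorem~\ref{th:angle} hold for large $n$ with $Q_u(m_t)$ in
place of $\omega_u(t)$.
\end{corollary}

Appendix \ref{a:cor} proves this and the following two consequences.

First, if $p=O(N)$, as in the setting of Johnstone and Lu, then (\ref{S}) is
necessary and sufficient for consistent estimation.

Second, let $u$ have $k=o(p)$ nonzero entries of equal magnitude, and put
\begin{equation}\label{flat}
 n^*=\frac{2k\log(p/k)}{\theta-\log(1+\theta)}.
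\end{equation}
The optimal risk tends to $1$ if $n\le(1-\epsilon)n^*$, and to $0$ if
$n\ge(1+\epsilon)n^*$. When $\theta\to0$ this agrees with the threshold computed
by Barbier and Macris (2019) in their range. Niles-Weed and Zadik (2020) proved
a transition of the same kind for a sparse tensor in additive Gaussian noise.

\medskip
We turn to minimax risk. Fix $q\in[0,2)$, and let $\Theta$ consist of the unit
vectors with $|u|_{(j)}\le b_j$ for all $j$, where
\[
 b_j=1\{j\le k\}\quad(q=0),\qquad\qquad b_j=Cj^{-1/q},\ \ C\ge1\quad(q>0).
\]
The sparsity $k$ and the radius $C$ may depend on $n$. For $q>0$, define the
effective sparsity $k\in(0,p]$ by $C^2k^{-2/q}=2N^{-1}\log(ep/k)$. Put
$T(m)=\sum_{m<j\le p}b_j^2$, and define $R_n\in[0,1]$ by
\begin{equation}\label{Rn}
 H(1-R_n)=\max_{0\le m\le p}\Bigl\{H\bigl((1-T(m))_+\bigr)-\frac{D(m)}n\Bigr\}.
\end{equation}

\begin{theorem}\label{th:minimax}
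Suppose that $k\to\infty$, $k/p\to0$, $\log p=o(N)$ and $\log N=o(n)$. Then
\[
 \inf_{\hat u}\sup_{u\in\Theta}E_u\sin^2\angle(\hat u,u)=(1+o(1))\,R_n .
\]
Moreover $R_n\to0$ if and only if $D(k)=o(N)$, and in that case
\begin{equation}\label{sharp}
 R_n\sim\frac2{2-q}\cdot\frac{2k\log(p/k)}N .
\end{equation}
\end{theorem}

The proof is in Appendix \ref{a:minimax}. For $q=0$, definition (\ref{Rn}) reads
\[
 \theta R_n+\log\Bigl(1-\frac{\theta R_n}{1+\theta}\Bigr)=\frac{2k\log(ep/k)}n,
\]
with $R_n=1$ if there is no root in $[0,1]$. For $q>0$, with $C$ and $\theta$
fixed and $p/n\to c>0$, formula (\ref{sharp}) becomes
\begin{equation}\label{JL}
 R_n\sim\frac{2C^q}{2-q}
 \Bigl(\frac{(2-q)(1+\theta)\log n}{n\theta^2}\Bigr)^{1-q/2}.
\end{equation}
The constant in (\ref{sharp}) is that of the sequence model with noise variance
$1/N$ (Johnstone 1994, Abramovich et al.\ 2006).

When $k\asymp p$, Theorem~\ref{th:angle} still applies, with additive error
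$o(1)$. If also $p=o(N)$, the risk vanishes and we do not determine its
constant. Ordinary PCA is already consistent in that case.

\section{A sparse PCA algorithm with the sharp constant}

Fix a small $\epsilon>0$. Put the first $n_1=\lceil\epsilon n\rceil$
observations in the columns of a matrix $X_1$, and the other $n_2$ in $X_2$. Let
$K$ be the largest integer in $[1,p]$ with $D(K)\le\epsilon^4N$.

1. \textit{Subset.} Let $\hat I$ index the $K$ rows of $X_1$ of largest norm.

2. \textit{Reduced PCA.} Let $\tilde u$ maximize $\|X_1^Tw\|$ over unit vectors
$w$ supported on $\hat I$.

[These two steps are the method of Johnstone and Lu. In the \emph{exhaustive}
version of the algorithm, $\tilde u$ instead maximizes over all $K$-sparse unit
vectors.]

3. \textit{Regression.} Compute $\xi=X_2^T\tilde u$, \
$y=X_2\xi/n_2-\tilde u$ \ and \ $\hat\tau=\|\xi\|/n_2$.

4. \textit{Shrinkage.} With $\lambda_j=\sqrt{2\log(6p/j)}$, let
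\[
 \hat\mu=\arg\min_\mu\Bigl\{\tfrac12\|y-\mu\|^2
   +\hat\tau\sum_j\lambda_j|\mu|_{(j)}\Bigr\}.
\]
Return $\hat u=\hat\mu/\|\hat\mu\|$, or any unit vector if $\hat\mu=0$.

[A second stage of regression type appears in Birnbaum et al.\ (2013) and in
Cai, Ma and Wu (2013). Step 4 is the SLOPE estimator of Bogdan et al.\ (2015).
Su and Cand\`es (2016) proved it sharply minimax for sparse regression.]

\subsection{Choice of $K$}

The subset is meant to be much larger than the support. It is about as large as
the noise in reduced PCA allows, and most of its members may be pure noise. To
be selected, a coordinate then needs an excess variance of order
$\sqrt{\log(ep/K)/n}$ rather than $\sqrt{\log p/n}$. Exact identification of the
support from the variances requires $n\gtrsim k^2\log p$ (Amini and Wainwright
2009), but the algorithm does not need it. No step uses $k$, $q$ or $C$, and
$\theta$ enters only through $K$.

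\subsection{Computational complexity}

Steps 1 and 3 take $O(np+p\log p)$ operations. Step 4 is a sort followed by an
isotonic regression and takes $O(p\log p)$. Step 2 needs one leading singular
vector of a $K\times n_1$ matrix. By comparison, forming the sample covariance
matrix in the usual way takes order $np^2$ operations.

\subsection{Risk}

\begin{theorem}\label{th:alg}
Suppose that $\log N=o(n)$ and that, for some $1\le m_0\le p$,
\begin{equation}\label{easy}
 Q_u(m_0)\to1,\qquad D(m_0)=o(N),\qquad m_0^2\log(e+p/N)=o(n\theta^2).
\end{equation}
Then for large $n$ and all $1\le m\le p$,
\begin{equation}\label{oracle}
 E_u\sin^2\angle(\hat u,u)\le1-Q_u(m)
  +\frac{1+O(\epsilon)}N\Bigl(\sqrt{2D(m)}+O(\sqrt m)\Bigr)^2,
\end{equation}
with absolute implied constants. The exhaustive version does not need the third
condition in (\ref{easy}).

In the setting of Theorem~\ref{th:minimax}, put $k_0=k$ if $q=0$ and
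$k_0=C^{2q/(2-q)}$ if $q>0$. If $R_n\to0$ and
$k_0^2\log(e+p/N)=o(n\theta^2)$, then
\[
 \sup_{u\in\Theta}E_u\sin^2\angle(\hat u,u)\le(1+O(\epsilon)+o(1))\,R_n .
\]
\end{theorem}

The proof is in Appendix \ref{a:alg}. If $\epsilon\to0$ slowly enough, the
algorithm is asymptotically minimax. In particular it attains (\ref{JL}).

To compare with earlier algorithms, take $\theta$ fixed and $p\asymp n$, so that
our condition is $k_0=o(\sqrt n)$. Birnbaum et al.\ (2013), Ma (2013) and Cai,
Ma and Wu (2013) also start from the variances. Their guarantees concern rates
and require $k_0\lesssim\sqrt{n/\log p}$. Deshpande and Montanari (2016) reach a
small multiple of $\sqrt n$ by thresholding the whole covariance matrix, and
Novikov (2023) reaches any fixed multiple in polynomial time. Neither gives a
sharp constant. For weak signals, polynomially larger $k_0$ is believed to be
beyond polynomial time (Berthet and Rigollet 2013, Gao, Ma and Zhou 2017). We
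therefore do not expect a fast algorithm throughout the range of
Theorems~\ref{th:angle} and~\ref{th:minimax}.

\appendix
\section{Appendix}

\subsection{Preliminaries}\label{a:prelim}

\textbf{Conventions.} Put $a=N/n=\theta^2/(1+\theta)$ and $\nu=\min(n,N)$.
Implied constants are absolute unless we say otherwise. In Appendices
\ref{a:entropy} and \ref{a:angle}, $o(\cdot)$ refers to $\nu\to\infty$ and is
uniform in $p$, $\theta$ and $u$. We drop the subscript $u$ from $\psi$, $h$ and
$\Phi$. The $p\times n$ data matrix is $X=\rho v^T+Z$, and $P_\rho$ is its law.

On $[0,1]$ we have $a\omega/2\le H'(\omega)\le a/2$. Hence, for
$0\le\omega\le\omega'\le1$,
\begin{equation}\label{H}
 a(\omega'-\omega)^2/4\le H(\omega')-H(\omega)\le a(\omega'-\omega)/2 .
\end{equation}
Treating $\theta\le1$ and $\theta\ge1$ separately gives
\begin{equation}\label{theta}
 1+\theta\le4N/\nu,\qquad n\theta^2=N(1+\theta)\le4N^2/\nu .
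\end{equation}

\textbf{Duality.} Let $\Lambda(r)=\max_{0\le\omega\le1}\{r\omega/2-tH(\omega)\}$.
At $\omega=2\psi'(r)\in[0,1]$ we have $\psi(r)=r\omega/2-h(\omega)$. So
$\psi(r)-\Lambda(r)\le\Phi(t)$ for all $r\ge0$. Conversely, given $\omega$, take
$r=2tH'(\omega)\le ta$. Then $\Lambda(r)=r\omega/2-tH(\omega)$, so
$\psi(r)-\Lambda(r)\ge tH(\omega)-h(\omega)$. Thus
\begin{equation}\label{dual}
 \Phi(t)=\max_{r\ge0}\{\psi(r)-\Lambda(r)\}
        =\max_{0\le r\le ta}\{\psi(r)-\Lambda(r)\}.
\end{equation}
When $\omega=\omega_u(t)$, equality forces $r=2tH'(\omega)$ to attain the
supremum defining $h(\omega)$. This proves (\ref{fixed}); if $\omega=0$, use
$\psi'(0)=0$.

\medskip
\textbf{Selection by sample variance.} For a set $\mathcal W$ of unit vectors,
let $\Gamma(\mathcal W)=E\sup_{w\in\mathcal W}|\ip gw|$. Two standard bounds are
$\Gamma\le\sqrt{2\log(2|\mathcal W|)}$ for a finite set, and
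$\Gamma\lesssim\sqrt{D(K)}$ for the $K$-sparse unit vectors. The matrix deviation
inequality (Liaw et al.\ 2017) states that, with probability at least
$1-2e^{-x^2}$,
\[
 \sup_{w\in\mathcal W}\bigl|\,\|Z^Tw\|-\sqrt n\,\bigr|\lesssim\Gamma(\mathcal W)+x .
\]

\begin{lemma}\label{l:select}
Fix $\mathcal W$ and $x\ge1$. With probability $1-O(e^{-x^2}+e^{-n/16})$, all
$w,w'\in\mathcal W$ with $\|X^Tw\|\ge\|X^Tw'\|$ satisfy
\[
 \ip wu^2\ge\ip{w'}u^2-O\bigl((\Gamma(\mathcal W)+x)/\sqrt N\bigr).
\]
\end{lemma}
\begin{proof}
Condition on $v$ with $n/2\le\|v\|^2\le2n$, and rotate $v$ to the first axis of
$\mathbb R^n$. Then
\[
 \|X^Tw\|^2=\bigl(\sqrt\theta\,\|v\|\ip wu+\ip gw\bigr)^2+\|Z'^Tw\|^2,
\]
where $g$ is the first column of the rotated noise and $Z'$ holds the other
$n-1$. By the deviation inequality and Gaussian concentration, $\|X^Tw\|$ is
uniformly within $O(\Gamma(\mathcal W)+x)$ of $f(\ip wu^2)$, where
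$f(\omega)=(n+\theta\|v\|^2\omega)^{1/2}$. Finally $f'\ge\sqrt N/6$ on $[0,1]$.
\end{proof}

\subsection{The relative entropy of the sample}\label{a:entropy}

\textit{Outline.} We show that $\Phi(t)$ approximates the divergence of $t$
observations from pure noise. We do so by exchanging observations, one at a
time, for signal in the sequence model. The argument follows the
Hamilton--Jacobi approach of Mourrat (2021). The use of It\^o calculus to pass
from the log likelihood to the posterior mean follows Reeves (2020). The point
here is to make the errors independent of $p$ and $u$.

\medskip
\textit{Details.} Let $U$ be uniform on $\cO(u)$. Given $U$, draw
$x_1,x_2,\dots$ from (\ref{model}) with $\rho=\sqrt\theta\,U$. Also observe
$y_r=rU+B_r$, where $B$ is an independent Brownian motion in $\mathbb R^p$. The
likelihood ratio of $(x_1,\dots,x_l,y_r)$ against pure noise is
\[
 \cL(l,r)=\ave_{w\in\cO(u)}\exp\Bigl\{\frac\theta{2(1+\theta)}
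  \sum_{i\le l}\ip w{x_i}^2-\frac l2\log(1+\theta)+\ip w{y_r}-\frac r2\Bigr\}.
\]
Put $F(l,r)=E\log\cL(l,r)$, so that $F(0,\cdot)=\psi$. Let $\bar u_r$ and $V_r$
be the posterior mean and covariance of $U$, with $l$ suppressed, and put
$\bar\omega(l,r)=E\|\bar u_r\|^2$. This is nondecreasing in both arguments. We
need three facts.

(a) By the filtering equations, $dW_r=dy_r-\bar u_r\,dr$ defines a Brownian
motion, and
\[
 d\bar u_r=V_r\,dW_r,\qquad
 d\log\cL=\ip{\bar u_r}{dW_r}+\tfrac12\|\bar u_r\|^2dr .
\]
Hence $\partial_rF=\bar\omega/2$ and $\partial_r\bar\omega=E\|V_r\|_F^2$.

(b) Let $\Delta(l,r)=F(l+1,r)-F(l,r)$. This is the expected divergence of the
predictive law of $x_{l+1}$ from $N_p(0,I)$. In terms of mutual information,
\[
 \Delta(l,r)=H(1)-I(U;x_{l+1}\mid x_1,\dots,x_l,y_r).
\]
So $0\le\Delta\le a/2$. Since the data are independent given $U$, $\Delta$ is
nondecreasing in both arguments.

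(c) Let $\lambda$ be the top eigenvalue of the posterior mean of $UU^T$. Along
the top eigenvector, the predictive law has mean zero and variance
$1+\theta\lambda$. Among laws with that variance, the Gaussian has the least
divergence from $N(0,1)$, namely $H(\lambda)$. Since
$\lambda\ge\|\bar u_r\|^2$, Jensen's inequality gives
\begin{equation}\label{Dlow}
 \Delta(l,r)\ge H(E\lambda)\ge H(\bar\omega(l,r)).
\end{equation}

The next lemma nearly reverses (\ref{Dlow}).

\begin{lemma}\label{l:key}
Fix $\delta\in(0,1)$. Uniformly for $l\le2n$ and $0\le r\le3N$,
\[
 \Delta(l,r)\le H\bigl(\bar\omega(l,r+\delta N)\bigr)+o(a).
\]
\end{lemma}
\begin{proof}
Fix an integer $J$, and put $s=\delta N/J$ and $\eta=J^{-1/2}+N/(s\sqrt\nu)$.
Note that $s^{-1/2}\le\eta$. Choose a window $[r_0,r_0+s]\subset[r,r+\delta N]$
on which $\bar\omega(l,\cdot)$ increases by at most $1/J$. Below, $r'$ ranges
over this window.

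\textit{Concentration of $\|\bar u_{r'}\|^2$.} By symmetry, $\log\cL$ has the
same conditional law for every value of $U$. So we may bound its variance by
the Gaussian Poincar\'e inequality given $U$, and then average over $U$. The
gradient in $x_i$ is $\theta/(1+\theta)$ times the posterior mean of
$U\ip U{x_i}$. Its mean square is at most
$\theta^2(1+\theta)^{-2}E\ip U{x_i}^2=a$. The covariance of $x_i$ has norm
$1+\theta$, and the gradient in $y_{r'}$ has norm at most one. By (\ref{theta}),
\begin{equation}\label{var}
 \operatorname{Var}\log\cL(l,r')\le l\theta^2+r'\lesssim N^2/\nu .
\end{equation}
Since $\bar u$ is a martingale, $E\|\bar u_{r'}-\bar u_{r_0}\|^2\le1/J$. So by
(a), the increment of $\log\cL$ over the window differs from
$s\|\bar u_{r_0}\|^2/2$ by at most $\sqrt s+sJ^{-1/2}$ in $L^1$. Together with
(\ref{var}), this gives
\begin{equation}\label{conc}
 E\bigl|\,\|\bar u_{r'}\|^2-\bar\omega(l,r_0)\bigr|\lesssim\eta .
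\end{equation}

\textit{One more observation.} Write $x=\sqrt\theta\,v_{l+1}U+z$ for $x_{l+1}$.
Given $v_{l+1}$, observing $x$ is equivalent to observing $y$ for a further time
$\theta v_{l+1}^2$. The chain rule for divergence therefore gives
\[
 \Delta(l,r')=\frac12E\int_0^{\theta v_{l+1}^2}\bar\omega(l,r'+b)\,db
   -I(v_{l+1};x\mid x_1,\dots,x_l,y_{r'}).
\]
Since $0\le\bar\omega\le1$, the window average of
$\bar\omega(l,r'+b)-\bar\omega(l,r')$ is at most $b/s$. On average, then, the
first term exceeds $\theta E\|\bar u_{r'}\|^2/2$ by at most $3\theta^2/(4s)$.
This is $O(a\eta)$ by (\ref{theta}).

For the second term, predict the Gaussian variable $v_{l+1}$ linearly from
$\ip{\bar u_{r'}}x$. This shows that the information is at least
\[
 \frac12E\log\Bigl(1+\frac{\theta\|\bar u_{r'}\|^2}{1+\theta\|V_{r'}\|_F}\Bigr)
 \ge\frac12E\log(1+\theta\|\bar u_{r'}\|^2)-\frac a2E\|V_{r'}\|_F .
\]
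The inequality holds because $b\mapsto\log\{1+\theta\omega/(1+\theta b)\}$ has
derivative at least $-a$ for $b\ge0$ and $\omega\le1$. By (a), the window
average of $E\|V_{r'}\|_F$ is at most $s^{-1/2}\le\eta$.

Now use the monotonicity of $\Delta$, and then (\ref{H}) and (\ref{conc}):
\[
 \Delta(l,r)\le\ave_{r'}EH(\|\bar u_{r'}\|^2)+O(a\eta)
  \le H(\bar\omega(l,r_0))+O(a\eta).
\]
Let $\nu\to\infty$ and then $J\to\infty$.
\end{proof}

\begin{proposition}\label{p:F}
Uniformly for integers $1\le t\le2n$, we have $F(t,0)=\Phi(t)+o(N)$.
\end{proposition}
\begin{proof}
\textit{Lower bound.} Let $\tilde F(s,r)$ be the average of $F(l,r)$ over
$l\sim\mathrm{Poisson}(s)$. By (b), $|\tilde F(t,0)-F(t,0)|\le a\sqrt t=o(N)$. By
(\ref{Dlow}) and Jensen's inequality,
$\partial_s\tilde F\ge H(\tilde\omega)$, where $\tilde\omega=2\partial_r\tilde F$.
For any $\omega\in[0,1]$, convexity of $H$ gives
\[
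 \frac d{ds}\tilde F\bigl(s,2(t-s)H'(\omega)\bigr)
 \ge H(\tilde\omega)-H'(\omega)\tilde\omega\ge H(\omega)-\omega H'(\omega).
\]
Integrate over $[0,t]$ and use
$\psi(2tH'(\omega))\ge t\omega H'(\omega)-h(\omega)$. The result is
$\tilde F(t,0)\ge tH(\omega)-h(\omega)$.

\textit{Upper bound.} Fix $\gamma\in(0,\frac14)$. For $0\le l\le t$ put
\[
 \Lambda_l(r)=\max_{0\le\omega\le1}\{r\omega/2-(t-l)H(\omega)-\gamma N\omega^2\},
 \qquad G_l=\max_{r\ge0}\{F(l,r)-\Lambda_l(r)\}.
\]
Let $\phi_l(r)$ be the maximizing $\omega$, so that $\Lambda_l'=\phi_l/2$. By
strong concavity, $\phi_l$ is nondecreasing and $(4\gamma N)^{-1}$-Lipschitz,
and $|\phi_{l+1}-\phi_l|\le(4\gamma n)^{-1}$. Also $\phi_l(0)=0$, and
$\phi_l(r)=1$ for $r\ge3N$. So $G_l$ is attained in $[0,3N]$. We have
$G_t\ge F(t,0)$, and (\ref{dual}) gives $G_0\le\Phi(t)+\gamma N$.

Let $r\le3N$ attain $G_{l+1}$. Since
$\Lambda_{l+1}(r)\ge\Lambda_l(r)+H(\phi_l(r))$,
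\begin{equation}\label{step}
 G_{l+1}-G_l\le\Delta(l,r)-H(\phi_l(r)).
\end{equation}
Moreover $\bar\omega(l+1,r)\ge\phi_{l+1}(r)$. This is the first order condition
if $r>0$, and is trivial if $r=0$. Put $s=\gamma^2N$. Monotonicity of
$\bar\omega$ and maximality of $r$ give
\[
 \frac s2\bigl\{\phi_{l+1}(r)+\bar\omega(l,r+s)\bigr\}
 \le F(l+1,r+2s)-F(l+1,r)\le s\,\phi_{l+1}(r+2s).
\]
It follows that $\bar\omega(l,r+s)\le\phi_l(r)+\gamma+(4\gamma n)^{-1}$. By
Lemma~\ref{l:key} with $\delta=\gamma^2$, the right side of (\ref{step}) is at
most $\gamma a/2+o(a)$. Summing over $l$ yields
$F(t,0)\le\Phi(t)+2\gamma N+o(N)$, and $\gamma$ is arbitrary.
\end{proof}

\subsection{Proof of Theorem \ref{th:angle}}\label{a:angle}

Directly from (\ref{Phi}), for $t<t'$,
\begin{equation}\label{slopes}
 H(\omega_u(t))\le\frac{\Phi(t')-\Phi(t)}{t'-t}\le H(\omega_u(t')).
\end{equation}
Let $\omega^*(l)$ be the largest value of $E\ip{\hat u}U^2$ over estimators
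based on $x_1,\dots,x_l$. It equals $E\lambda$ in (\ref{Dlow}) with $r=0$.

\medskip
\textbf{Part (i).} Put $t=\lfloor(1+\epsilon)n\rfloor$. By (\ref{Dlow}),
monotonicity of $\Delta$, Proposition~\ref{p:F} and (\ref{slopes}),
\[
 H(\omega^*(n))\le\Delta(n,0)\le\frac{F(t,0)-F(n,0)}{t-n}\le H(\omega_u(t))+o(a).
\]
Now apply (\ref{H}).

\medskip
\textbf{Part (ii).} \textit{Outline.} We first reach the bound with the help of
$y_r$, then dispense with $y_r$, and finally dispense with knowledge of
$\cO(u)$. The last two steps choose among candidates using fresh observations,
as in the aggregation estimator of Cai, Ma and Wu (2013).

\textit{Details.} Put $l_j=\lceil(1-\epsilon)n\rceil+j\lfloor\epsilon n/4\rfloor$
for $j=0,1,2$.

\textit{Step 1.} Fix $\delta\in(0,1)$ and put $r=\delta N$. As in part (i),
\[
 \Delta(l_1,0)\ge\frac{F(l_1,0)-F(l_0,0)}{l_1-l_0}\ge H(\omega_u(l_0))-o(a).
\]
So Lemma~\ref{l:key} gives $\bar\omega(l_1,r)\ge\omega_u(l_0)-o(1)$. Let $w(y)$
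be the unit vector along the posterior mean given $x_1,\dots,x_{l_1}$ and
$y_r=y$. Then $E\ip{w(y_r)}U^2\ge\bar\omega(l_1,r)$.

\textit{Step 2.} Condition on $U$ and $x_1,\dots,x_{l_1}$. Let $P=N_p(rU,rI)$,
$P'=N_p(0,rI)$ and $f(y)=\ip{w(y)}U^2$. Since $0\le f\le1$, the set
$A=\{f\ge E_Pf-\delta\}$ has $P(A)\ge\delta/2$. Under $P$, the variable
$\log(dP/dP')$ is $N(r/2,r)$. Chebyshev's inequality gives
\[
 P'(A)\ge e^{-3r/4}(\delta/2-16/r).
\]
Now simulate $\lceil e^r\rceil$ independent points $y$ from $P'$, which needs no
knowledge of $U$. With probability $1-o(1)$, one of them lies in $A$. Among the
resulting vectors $w(y)$, select the one with the largest sample variance on
observations $l_1+1,\dots,l_2$. By Lemma~\ref{l:select} with $x=N^{1/4}$, the
selection costs $O(\sqrt{\delta/\epsilon})+o(1)$ in squared cosine. Since
$\delta$ is arbitrary,
\begin{equation}\label{bayes}
 \omega^*(l_2)\ge\omega_u(l_0)-o(1).
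\end{equation}

\textit{Step 3.} Put $m=\lceil N^3\rceil$ and $\eta=N^{-2/3}$. Write
$u=u^h+u^t$, where the head $u^h$ keeps the $\min(m,p)$ largest entries and the
tail $u^t$ keeps the rest. Form $u^\flat$ from $u^h$ by setting magnitudes below
$\eta/\sqrt m$ to zero and rounding the others down to integer powers of
$1+\eta$. Then $\|u^h-u^\flat\|\le2\eta$. There are $O(\eta^{-1}\log N)$
possible nonzero magnitudes, each used at most $m$ times. So the number of
possible sets $\cO(u^\flat)$ is $\exp\{O(N^{2/3}\log^2N)\}=e^{o(N)}$.

Let $\pi$ be a uniformly random signed permutation. For $\|z\|\le1$ and an
estimator $w$, put $S(w,z)=E\ip w{\pi z}^2$, where $w$ is computed from $l_2$
observations with $\rho=\sqrt\theta\,\pi z$. We claim that
\begin{equation}\label{claim}
 \sup_w|S(w,u)-S(w,u^\flat)|=o(1).
\end{equation}
To prove this, condition on all of $\pi$ except the signs of the tail.

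First, the tail contributes little to the inner product. Its entries are at
most $m^{-1/2}$, so $E\exp\{m\ip w{\pi u^t}^2/4\}\le\sqrt2$ for each fixed unit
vector $w$. The mutual information between the signs and the data is at most
$nH(1)\le N/2$. By the Donsker--Varadhan inequality, every estimator has
\[
 E\ip w{\pi u^t}^2\le(4/m)(N/2+1)=o(1).
\]

Second, deleting the tail hardly changes the law of the data. Reveal the head
rows of the data matrix, and then the tail rows one at a time. Given the
earlier rows and their signs, $v\sim N(\mu,\kappa I)$ with
$1/(1+\theta)\le\kappa\le1$, and $\mu\sim N(0,(1-\kappa)I)$. The next row is
$\pm\rho_jv$ plus noise. Its components orthogonal to $\mu$ contribute at most
$n\rho_j^4/4$ to its divergence from $N(0,I)$. For the independent component
along $\mu$, condition on the size $b$ of the shift and use the $\chi^2$ bound
\[
 \KL\bigl(\tfrac12N(b,1)+\tfrac12N(-b,1)\,\big\|\,N(0,1)\bigr)
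 \le\log\cosh b^2\le b^4/2 .
\]
By the chain rule and convexity of divergence, the total divergence is at most
a constant times
\[
 \sum_{\rm tail}\rho_j^4\Bigl\{n+\frac{n^2\theta^2}{(1+\theta)^2}\Bigr\}
 \le\frac{n\theta^2+N^2}m=o(1).
\]

Third, rounding hardly changes the law. If $\|\rho\|^2,\|\rho'\|^2\le\theta$,
then
\[
 \KL(P_\rho\|P_{\rho'})\le2n\min(1,\theta)\|\rho-\rho'\|^2 .
\]
One bound follows by conditioning on $v$. The other follows from
$\KL(N(0,\Sigma)\|N(0,\Sigma'))\le\frac12\|\Sigma-\Sigma'\|_F^2$, which holds for
$\Sigma,\Sigma'\succeq I$. Rounding therefore costs $O(N\eta^2)=o(1)$ in
divergence. Pinsker's inequality and $\|u^h-u^\flat\|=o(1)$ now give
(\ref{claim}).

For each possible $\cO(u^\flat)$, compute the estimator that maximizes
$S(\cdot,u^\flat)$. By (\ref{claim}), one of these has
$S(w,u)\ge\omega^*(l_2)-o(1)$. Select among them using the last $n-l_2$
observations. By Lemma~\ref{l:select} this costs $o(1)$. With (\ref{bayes}), we
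obtain (ii) on average over $\cO(u)$. To obtain it at $u$ itself, apply a
uniformly random signed permutation to the data and undo it on the estimate.

If only an upper bound $\theta_0\asymp\theta$ is known, run Step 3 with
$\theta_0$ and $\rho/\sqrt{\theta_0}$ in place of $\theta$ and $u$. The proof of
(\ref{claim}) used only $\|u\|\le1$. \qed

\subsection{Proof of Corollary \ref{cor}}\label{a:cor}

\textit{Necessity of (\ref{S}).} If some estimator is consistent on $\cO(u)$,
then Theorem~\ref{th:angle}(i) gives $\omega_u(2n)\to1$. By (\ref{fixed}) at
sample size $2n$, the Bayes mean squared error of the sequence model at $r=2N$
tends to zero. Revealing all the $|U_j|$ shows that this error is at least
$\sum_ju_j^2f(2Nu_j^2)$. Here $f(r)$ is the error in estimating a random sign at
signal-to-noise ratio $r$, which is positive and decreasing. So for each fixed
$L$, the coordinates with $Nu_j^2\le L$ carry vanishing energy. There are at
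most $N/L$ other coordinates. Letting $L\to\infty$ slowly gives (\ref{S}).

\textit{The formula.} Assume (\ref{S}). We show that, uniformly for $r\le2N$,
\begin{equation}\label{psisparse}
 \psi(r)=\max_{0\le m\le K}\{rQ_u(m)/2-D(m)\}+o(N).
\end{equation}
For the lower bound, use $\psi(r)=r/2-I(U;y)$. The set of positions of the $m$
largest entries of $U$ has entropy at most $D(m)$. Given this set, the Gaussian
capacity bound limits the information to
$\frac m2\log(1+r/m)+\frac r2(1-Q_u(m))$. The first term is at most
$\sqrt{rK}/2=o(N)$.

For the upper bound, put $\eta=1-Q_u(K)$, and let $I$ index the $K$ largest
entries of $u$. By symmetry,
\[
 \psi(r)=E\log\ave_{w=\pi u}\exp\{\sqrt r\ip wy-r/2\},\qquad y=\sqrt r\,u+g .
\]
Bound $r\ip{w_{I^c}}{u_{I^c}}$ by $r\sqrt\eta$, and move the expectation over
$g_{I^c}$ inside the logarithm by Jensen's inequality. The exponent becomes
$\sqrt r\ip{w_I}{y_I}-r\|w_I\|^2/2+r\sqrt\eta$. Let $A\subset I$ be the set of
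positions in $I$ to which $\pi$ sends an index in $I$. Then
$\|w_{I\setminus A}\|^2\le\eta$, so the exponent is at most
\[
 \tfrac12\|y_A\|^2+\sqrt{r\eta}\,\|y_I\|+r\sqrt\eta
 \le\tfrac r2Q_u(|A|)+O\bigl(r\sqrt\eta+\sqrt r\,\|g_I\|+\|g_I\|^2\bigr).
\]
The remainder does not depend on $w$ and has mean $o(N)$. There are $2^K$ sets
$A$, and each has probability at most $(K/p)^{|A|}\le e^{K-D(|A|)}$. This proves
(\ref{psisparse}).

Insert (\ref{psisparse}) in (\ref{dual}), and use
$\max_{0\le r\le ta}\{r\omega/2-\Lambda(r)\}=tH(\omega)$. For $t\le2n$,
\[
 \Phi(t)=\max_m\{tH(Q_u(m))-D(m)\}+o(N).
\]
Here $m$ may range up to $p$, because $D$ is increasing and $Q_u(K)\to1$. The
maximum on the right satisfies (\ref{slopes}) with $Q_u(m_t)$ in place of
$\omega_u(t)$. So whenever $t'-t\asymp n$ and $t'\le2n$,
\[
 \omega_u(t)\le Q_u(m_{t'})+o(1),\qquad Q_u(m_t)\le\omega_u(t')+o(1).
\]
Apply Theorem~\ref{th:angle} with $\epsilon/2$.

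\textit{The two consequences.} If $p=O(N)$ and (\ref{S}) holds, then
$D(K)=o(N)$, so $Q_u(m_t)\to1$ for $t\asymp n$. For (\ref{flat}), additional
observations can only help, so we may assume $n^*=O(n)$. Then $k=o(N)$. For
$m=xk\le k$, the objective is
\[
 tH(x)-xn^*H(1)+O(k)\le x(t-n^*)H(1)+o(N),
\]
with equality up to $o(N)$ at $x=0$ and $x=1$. So the maximizing $x$ tends to
$0$ or $1$ according to the sign of $t-n^*$, provided $|t-n^*|\asymp n$. \qed

\subsection{Proof of Theorem \ref{th:alg}}\label{a:alg}

\textit{Outline.} We show in turn that (i) $\hat I$ captures almost all the
energy, (ii) $\tilde u$ is close to $\pm u$, (iii) $y$ nearly follows a sequence
model, and (iv) shrinkage gives (\ref{oracle}). Call an event \emph{likely} if
it has probability $1-o(1/N)$. Since $\log N=o(\nu)$, it is enough that the
failure probability be exponentially small in $\nu$.

\medskip
\textit{Details.} Step (i). We may assume $K<p$. In this step constants may
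depend on $\epsilon$, and we write $n$ and $X$ for $n_1$ and $X_1$. Put
$L=\log(ep/K)$. Since $KL\asymp N$, we have $L\lesssim\log(e+p/N)$. By concavity
of $D$, $m_0/K\le D(m_0)/D(K)\to0$.

Condition on $v$ with $n/2\le\|v\|^2\le2n$. For a fixed set $I$ of rows,
$\|X_I\|_F$ is a 1-Lipschitz function of $Z$ with mean square
$f_I^2=n|I|+\theta\|v\|^2\|u_I\|^2$. Let $A$ index those of the $m_0$ largest
entries of $u$ that $\hat I$ misses. There are at most $e^{KL}$ possible values
of $\hat I$, and $2^{m_0}$ of $A$. By Gaussian concentration and a union bound,
it is likely that
\[
 \|X_{\hat I}\|_F\le f_{\hat I}+O(\sqrt{KL}),\qquad
 \|X_A\|_F\ge f_A-O\bigl((m_0+\sqrt N)^{1/2}\bigr).
\]
The selection rule implies $\|X_A\|_F^2\le(|A|/K)\|X_{\hat I}\|_F^2$. After
squaring the two bounds, the terms $n|A|$ cancel and leave
\[
 \|u_A\|^2\lesssim\frac{m_0}K+\frac{m_0\sqrt L}{\theta\sqrt n}+\frac{m_0L}{n\theta}
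 +\Bigl\{\frac{(m_0+\theta)(m_0+\sqrt N)}{n\theta^2}\Bigr\}^{1/2}.
\]
The second term vanishes by (\ref{easy}). The third is $O(m_0/K)$, since
$N\lesssim n\theta$. The last vanishes because $m_0=o(\theta\sqrt n)$, while
$m_0+\sqrt N$ is both $O(\theta\sqrt n)$ and $o(n\theta)$. So it is likely that
$\|u_{\hat I}\|^2=1-o(1)$.

Step (ii). Apply Lemma~\ref{l:select} to $X_1$ and the $K$-sparse unit vectors,
with $x=\epsilon^2\sqrt N$. Compare $\tilde u$ with
$u_{\hat I}/\|u_{\hat I}\|$. In the exhaustive version, compare it instead with
the normalized restriction of $u$ to its $m_0$ largest entries; step (i) is then
not needed. In either case, with $c=\ip{\tilde u}u$, it is likely that
$c^2\ge1-O(\epsilon)$.

Step (iii). Write $X_2=\rho v^T+Z$ and $\zeta=Z^T\tilde u$, so that
$\xi=\sqrt\theta\,cv+\zeta$. Given $X_1$, the matrix $(I-\tilde u\tilde u^T)Z$ is
independent of $(v,\zeta)$. Take an independent $g_0\sim N(0,1)$ and put
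\[
 g=(I-\tilde u\tilde u^T)Z\xi/\|\xi\|+g_0\tilde u .
\]
Then $g\sim N_p(0,I)$ is independent of $(X_1,v,\zeta)$, and
\[
 y=\alpha u+\hat\tau g+b\tilde u,\qquad
 \alpha=\frac{\sqrt\theta\ip v\xi}{n_2},\qquad
 b=\frac{\ip\zeta\xi}{n_2}-1-\hat\tau g_0 .
\]
Direct computation gives $Eb^2\lesssim(1+\theta)/n=\theta^2/N$. By $\chi^2$ and
Gaussian tail bounds, it is likely that $|\alpha-\theta c|\le\epsilon\theta$ and
$\|\xi\|^2\le(1+\epsilon)(1+\theta)n_2$. So on a likely event that is independent
of $g$,
\begin{equation}\label{good}
 \hat\tau^2/\alpha^2\le(1+O(\epsilon))/N,\qquad\alpha^2\ge\theta^2/2 .
\end{equation}

Step (iv). We use a standard subgradient argument; compare Bellec, Lecu\'e and
Tsybakov (2018). Let $\mu_m$ keep the $m$ largest entries of $\alpha u$. Define a
vector $d$ as follows. At the $j$th largest entry, $j\le m$, it equals
$\pm\lambda_j$, with the sign of that entry (either sign if the entry is zero).
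On the other coordinates it equals $g$, with the $j$th largest magnitude among
them clipped at $\lambda_{m+j}$. Then $\ip d\mu\le\sum_j\lambda_j|\mu|_{(j)}$ for
all $\mu$, with equality at $\mu_m$. So $d$ is a subgradient at $\mu_m$.
Monotonicity of subgradients gives
$\ip{y-\hat\mu-\hat\tau d}{\hat\mu-\mu_m}\ge0$, and completing the square yields
\begin{equation}\label{prox}
 \|\hat\mu-\alpha u\|^2\le\alpha^2(1-Q_u(m))+\|\hat\tau(g-d)+b\tilde u\|^2 .
\end{equation}

A union bound shows that $P\{|g|_{(j)}^2>2\log(ep/j)+x\}\le e^{-jx/2}$. Hence
$E(|g|_{(j)}^2-\lambda_{m+j}^2)_+$ is at most $2\log(m/j)+2/j$ for $j<m$, and at
most $(2/j)(e/3)^j$ for $j\ge m$. These terms sum to $O(m)$. Also
$\sum_{j\le m}\lambda_j^2\le2D(m)+4m$. Therefore
\[
 (E\|g-d\|^2)^{1/2}\le\sqrt{2D(m)}+O(\sqrt m).
\]
Since $\sin^2\angle(\hat u,u)\le\|\hat\mu-\alpha u\|^2/\alpha^2$, inequalities
(\ref{good}) and (\ref{prox}) give (\ref{oracle}). The exceptional event
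contributes $o(1/N)$, which is absorbed in the $O(\sqrt m)$ term.

For the last assertion we use the evaluation of $R_n$ at the start of Appendix
\ref{a:minimax}. Take $m=\lceil k\rceil$ and $m_0=\lceil\min(k,M_nk_0)\rceil$,
with $M_n\to\infty$ slowly. Then $T(m_0)\to0$, so (\ref{easy}) holds along every
sequence in $\Theta$. Since $m=o(D(m))$ and $T(m)+2D(m)/N\sim R_n$, the bound
follows from (\ref{oracle}). \qed

\subsection{Proof of Theorem \ref{th:minimax}}\label{a:minimax}

\textbf{Evaluation of $R_n$.} Passing to subsequences, assume that
$D(k)/N\to\beta\in[0,\infty]$. Locally uniformly in $x>0$, we have
$D(xk)\sim xD(k)$ and, if $q>0$,
\begin{equation}\label{scale}
 T(xk)\sim\frac q{2-q}\,x^{1-2/q}\cdot\frac{2D(k)}N .
\end{equation}
If $q=0$, then $T(m)\ge1$ for $m<k$, and $T(k)=0$.

Suppose that $\beta=0$. As $x\to0$, $H(1)-H(1-x)\sim ax/2$ uniformly in $\theta$.
So (\ref{Rn}) gives $R_n\sim\min_m\{T(m)+2D(m)/N\}$. By (\ref{scale}) and the
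monotonicity of $T$ and $D$, this minimum is asymptotically attained at
$m=\lceil k\rceil$. This proves (\ref{sharp}).

Suppose that $\beta>0$. Then $D(m)/N$ is bounded below for $m\ge k$, and $T(m)$
is bounded below for $m<k$. So $R_n$ is bounded away from zero. The same
dichotomy shows that $R_n=1$ eventually if $\beta$ exceeds a constant depending
on $q$.

\medskip
\textbf{Vanishing risk: $\beta=0$.} The upper bound follows from (\ref{oracle})
for the exhaustive version, with $m=m_0=\lceil k\rceil$.

For the lower bound we use an independent blocks prior, as in the sequence
model (Johnstone 2019, Ch.~8). Let $M=k-1$ if $q=0$. Otherwise let
$M=\lfloor Ak\rfloor$ for a large constant $A$. Among coordinates $2,\dots,p$,
form $M$ disjoint blocks of length $B=\lfloor(p-1)/M\rfloor$. Then
$\log B\sim\log(p/k)\to\infty$. In block $j$, put a single entry $d_j>0$ at a
uniformly random position, independently across blocks, where
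\[
 d_j^2=\min\{b_{j+1}^2,\ 2(1-\epsilon)N^{-1}\log B\}.
\]
Put the remaining energy in $u_1>0$. We have $\sum d_j^2\to0$, so $u\in\Theta$.
Also $\lim_n\sum d_j^2/R_n$ tends to $1$ as $\epsilon\to0$ and $A\to\infty$. For
$q>0$ this is because $\int_0^\infty\min(x^{-2/q},1)\,dx=2/(2-q)$.

Every such $u$ is within $o(1)$ of the first basis vector. The Bayes estimator
is the top eigenvector of the posterior mean of $uu^T$, so with a suitable sign
it is too. Its loss is therefore $(1-o(1))\|\hat u-u\|^2$. Given the data and
the positions in all other blocks, let $\Pi_j$ be the posterior probability of
the true position in block $j$. The Bayes risk is at least
$(1-o(1))\sum_jd_j^2(1-E\Pi_j)$. It remains to show that $E\Pi_j\to0$ uniformly
in $j$.

Let $\rho'$ be $\rho$ with block $j$ set to zero. Let $\ell_i$ be the likelihood
ratio of position $i$ against $P_{\rho'}$. Write $\ell_*$ for its value at the
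true position, and $\bar\ell$ for its average over the block. Then
$\Pi_j=\ell_*/(B\bar\ell)$. Under the mixture, $P(\bar\ell\le x)\le x$ for all
$x>0$. Next,
\[
 E\log\ell_*=\KL(P_\rho\|P_{\rho'})=n\{H(1)-H(1-d_j^2)\}
 \le Nd_j^2/2\le(1-\epsilon)\log B .
\]
Let $\kappa_i$ be the eigenvalues of $(I+\rho'\rho'^T)^{-1}(I+\rho\rho^T)$, and
put $f(\kappa)=\kappa-1-\log\kappa$. The mean of $\log\ell_*$ is
$\frac n2\sum f(\kappa_i)$, and its variance is $\frac n2\sum(\kappa_i-1)^2$.
Since $(\kappa-1)^2\lesssim f(\kappa)+f(\kappa)^2$, the variance is
$O(\log B+n^{-1}\log^2B)=o(\log^2B)$. So with probability tending to one,
$\ell_*\le B^{1-\epsilon/2}$ and $\bar\ell\ge B^{-\epsilon/4}$. On this event
$\Pi_j\le B^{-\epsilon/4}$, as required.

\medskip
\textbf{Nonvanishing risk: $0<\beta<\infty$.} Additive errors $o(1)$ now suffice.
We have $k=o(N)$. Choose $K$ with $K/k\to\infty$ and $K=o(\min(N,p))$. Then
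$T(K)\to0$, so (\ref{S}) holds along every sequence in $\Theta$, and
Corollary~\ref{cor} applies.

Let $R(t)$ be defined by (\ref{Rn}) with $t$ in place of $n$. Any maximizer there
has $D(m)\le tH(1)$. So by (\ref{H}), $R(t)=R_n+O(\sqrt\epsilon)$ when
$|t-n|\le2\epsilon n$ and $\epsilon\le1/4$.

For every $u\in\Theta$,
\[
 tH(Q_u(m_t))\ge\max_m\{tH(Q_u(m))-D(m)\}\ge tH(1-R(t)).
\]
Taking $t=(1-\epsilon)n$ gives the upper bound on the risk.

For the lower bound we construct a least favourable $u$. Put
$t'=(1+2\epsilon)n$ and $\omega_0=1-R(t')$, and define
\[
 \bar Q(m)=H^{-1}\bigl(H(\omega_0)+D(m)/t'\bigr),
\]
with $H$ inverted on $[0,\infty)$. This function is increasing and concave. By
the definition of $R(t')$, it satisfies $\bar Q(m)\ge1-T(m)$. Set $s_0=\omega_0$
and
\[
 s_m=\min\{\bar Q(m),\ s_{m-1}+b_m^2,\ 1\},\qquad m=1,\dots,p .
\]
Unrolling the recursion gives $s_p=\min\{1,\min_m[\bar Q(m)+T(m)]\}=1$. The
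increments satisfy $s_m-s_{m-1}\ge s_{m+1}-s_m\ge0$. If $s_m$ equals the first
entry of the minimum, this follows from concavity of $\bar Q$. If it equals the
second, it follows from $b_m\ge b_{m+1}$. If it equals the third, it is trivial.

Thus $u_1^2=s_1$ and $u_m^2=s_m-s_{m-1}$, $m\ge2$, define a vector $u\in\Theta$
with $Q_u(1)\ge\omega_0$ and $Q_u\le\bar Q$. Let $t=(1+\epsilon)n$ and $m=m_t$.
Then
\[
 tH(Q_u(m))-D(m)\ge tH(\omega_0)-D(1),\qquad
 t'H(Q_u(m))-D(m)\le t'H(\omega_0).
\]
Subtracting gives $\epsilon n\{H(Q_u(m))-H(\omega_0)\}\le D(1)=o(N)$. So
$Q_u(m_t)\le\omega_0+o(1)$. By Corollary~\ref{cor}, every estimator has maximum
risk at least $R_n-O(\sqrt\epsilon)-o(1)$ on $\cO(u)\subset\Theta$.

\medskip
\textbf{The case $\beta=\infty$.} Reduce $k$, or $C$, until $D(k)/N$ tends to a
large finite limit. Since $\log p=o(N)$, the reduced $k$ still tends to
infinity. For $q>0$ the reduced $C$ does too, because $C^2=2k^{2/q-1}D(k)/N$. The
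smaller class has $R_n=1$, so by the previous case its minimax risk tends to
one. The same is then true of $\Theta$. \qed

\section*{References}
{\small
\begin{list}{}{\leftmargin1.5em\itemindent-1.5em\itemsep0pt\parsep0pt}
\item Abramovich, F., Benjamini, Y., Donoho, D. and Johnstone, I. (2006). Adapting to unknown sparsity by controlling the false discovery rate. \emph{Ann. Statist.} 34.
\item Amini, A. and Wainwright, M. (2009). High-dimensional analysis of semidefinite relaxations for sparse principal components. \emph{Ann. Statist.} 37.
\item Aubin, B., Loureiro, B., Maillard, A., Krzakala, F. and Zdeborov\'a, L. (2019). The spiked matrix model with generative priors. arXiv:1905.12385.
\item Barbier, J. and Macris, N. (2019). 0--1 phase transitions in sparse spiked matrix estimation. arXiv:1911.05030.
\item Bellec, P., Lecu\'e, G. and Tsybakov, A. (2018). Slope meets Lasso: improved oracle bounds and optimality. \emph{Ann. Statist.} 46.
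\item Berthet, Q. and Rigollet, P. (2013). Complexity theoretic lower bounds for sparse principal component detection. \emph{Proc. COLT}.
\item Birnbaum, A., Johnstone, I., Nadler, B. and Paul, D. (2013). Minimax bounds for sparse PCA with noisy high-dimensional data. \emph{Ann. Statist.} 41.
\item Bogdan, M., van den Berg, E., Sabatti, C., Su, W. and Cand\`es, E. (2015). SLOPE---adaptive variable selection via convex optimization. \emph{Ann. Appl. Stat.} 9.
\item Cai, T., Ma, Z. and Wu, Y. (2013). Sparse PCA: optimal rates and adaptive estimation. \emph{Ann. Statist.} 41.
\item Deshpande, Y. and Montanari, A. (2016). Sparse PCA via covariance thresholding. \emph{J. Mach. Learn. Res.} 17.
\item Gao, C., Ma, Z. and Zhou, H. (2017). Sparse CCA: adaptive estimation and computational barriers. \emph{Ann. Statist.} 45.
\item Guo, D., Shamai, S. and Verd\'u, S. (2005). Mutual information and minimum mean-square error in Gaussian channels. \emph{IEEE Trans. Inform. Theory} 51.
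\item Johnstone, I. (1994). Minimax Bayes, asymptotic minimax and sparse wavelet priors. In \emph{Statistical Decision Theory and Related Topics V}, Springer.
\item Johnstone, I. (2019). \emph{Gaussian Estimation: Sequence and Wavelet Models}. Book draft.
\item Johnstone, I. and Lu, A. (2004). Sparse principal components analysis. arXiv:0901.4392.
\item Liaw, C., Mehrabian, A., Plan, Y. and Vershynin, R. (2017). A simple tool for bounding the deviation of random matrices on geometric sets. In \emph{Geometric Aspects of Functional Analysis}, Springer.
\item Ma, Z. (2013). Sparse principal component analysis and iterative thresholding. \emph{Ann. Statist.} 41.
\item Miolane, L. (2017). Fundamental limits of low-rank matrix estimation: the non-symmetric case. arXiv:1702.00473.
\item Mourrat, J.-C. (2021). Hamilton--Jacobi equations for mean-field disordered systems. \emph{Ann. H. Lebesgue} 4.
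\item Niles-Weed, J. and Zadik, I. (2020). The all-or-nothing phenomenon in sparse tensor PCA. arXiv:2007.11138.
\item Novikov, G. (2023). Sparse PCA beyond covariance thresholding. arXiv:2302.10158.
\item Paul, D. (2007). Asymptotics of sample eigenstructure for a large dimensional spiked covariance model. \emph{Statist. Sinica} 17.
\item Reeves, G. (2020). Information-theoretic limits for the matrix tensor product. arXiv:2005.11273.
\item Su, W. and Cand\`es, E. (2016). SLOPE is adaptive to unknown sparsity and asymptotically minimax. \emph{Ann. Statist.} 44.
\item Vu, V. and Lei, J. (2012). Minimax rates of estimation for sparse PCA in high dimensions. arXiv:1202.0786.
\end{list}}

\end{document}
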